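\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hof}[1]{\|#1\|_{\mathrm{Hofer}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{thmA}{Theorem A}

\title{\textbf{Uniqueness of Hofer's geometry among\\ bi-invariant length metrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, up to bi-Lipschitz equivalence, Hofer's metric is the only bi-invariant length metric on the group of Hamiltonian diffeomorphisms of a closed and connected symplectic manifold. This was known for Finsler metrics. In fact, if a single non-constant continuous path has finite length in a bi-invariant metric, then that metric is dominated by Hofer's, and the two are equivalent on a $C^1$-neighbourhood of the identity. For an arbitrary bi-invariant metric we obtain a dichotomy: either it dominates the volume of the support, or it is continuous, obeys an energy--capacity inequality, and dominates Hofer's metric near the identity. One ingredient is a bounded form of Banyaga's simplicity theorem, which lifts the flexibility theorem of Buhovsky and Stoki\'c from the Lie algebra to the group.
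\end{abstract}

\section{Introduction and main results}

Let $(M,\omega)$ be a closed and connected symplectic manifold of dimension $2n\geq 2$. We give $G=\Ham(M,\omega)$ the $C^\infty$-topology, and continuity refers to this topology throughout. A bi-invariant metric $d$ on $G$ is the same thing as a conjugation-invariant norm $\nu=d(\id,\cdot)$, which we simply call a \emph{norm}. The basic example is Hofer's norm \cite{Ho,LM},
\[\Hof{\Phi}=\inf\Big\{\int_0^1\osc H_\lambda\,d\lambda\ \Big|\ \phi^1_H=\Phi\Big\},\qquad \osc=\max-\min .\]
The \emph{length} of a continuous path $(g_s)_{s\in[0,1]}$ in $G$ is the supremum of $\sum_i d(g_{s_i},g_{s_{i+1}})$ over all partitions of $[0,1]$. We call $d$ a \emph{length metric} if the distance between any two elements is the infimum of the lengths of continuous paths joining them. Our main result is the following uniqueness theorem.

\begin{thm}\label{ThmMain}
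There is a $C^1$-neighbourhood $\mathcal U\subset G$ of the identity with the following property. If $\nu$ is a norm for which at least one non-constant continuous path has finite length, then for some $C>0$
\[\nu\leq C\Hof{\cdot}\ \text{ on } G,\qquad\qquad \nu\geq C^{-1}\Hof{\cdot}\ \text{ on }\mathcal U .\]
In particular, every bi-invariant length metric on $G$ is bi-Lipschitz equivalent to Hofer's metric.
\end{thm}

The question of whether Hofer's geometry is unique goes back to Eliashberg and Polterovich \cite{EP}. It has been answered for Finsler metrics, that is, for those generated by a norm on the Lie algebra $C^\infty_0(M)$ of zero-mean functions.

\begin{thmA}[Ostrover--Wagner \cite{OW}; Buhovsky--Ostrover \cite{BO}; Buhovsky--Stoki\'c \cite{BS}]
The Finsler pseudo-metric generated by a $G$-invariant norm on $C^\infty_0(M)$ either vanishes or is bi-Lipschitz equivalent to Hofer's metric.
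\end{thmA}

Here \cite{OW} gives the lower bound. The upper bound was proved for continuous norms in \cite{BO}, and again by Lempert \cite{Le}, and the continuity assumption was removed in \cite{BS}. Open manifolds are treated in \cite{BS2}. All these arguments start from a norm on the Lie algebra. In Theorem \ref{ThmMain} no such norm is given, the metric is not assumed continuous, and the path is not assumed differentiable. A non-degenerate Finsler metric is a length metric, so Theorem A follows from Theorem \ref{ThmMain}. We do not use it in the proof.

\begin{rem}
The norm $\Hof{\cdot}^{1/2}$ shows that the hypothesis of Theorem \ref{ThmMain} cannot be dropped. The norm $\min(\Hof{\cdot},1)$ shows that the lower bound cannot be global when the Hofer diameter is infinite. We make no claim about metrics $d$ that are intrinsic only with respect to $d$-continuous paths.
\end{rem}

Our second result has no hypothesis on the norm. Put
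\[|\Phi|=\frac{\Vol\{x\in M\mid \Phi(x)\neq x\}}{\Vol M}.\]
This is a norm on $G$, the analogue of the Hamming norm on a permutation group.

\begin{thm}\label{ThmDich}
Every norm $\nu$ on $G$ satisfies exactly one of the following:
\begin{enumerate}
\item $\nu\geq c\,|\cdot|$ on $G$, for some $c>0$.
\item $\nu$ is continuous, and $\nu\geq c\Hof{\cdot}$ on $\mathcal U$, for some $c>0$.
\end{enumerate}
\end{thm}

Eliashberg and Polterovich \cite{EP} observed that open sets have positive displacement energy with respect to any norm. In the second case we obtain a quantitative form of this: the energy of a coordinate cube is at least a fixed multiple of its capacity (Corollary \ref{CorEC}).

The upper bounds come from flexibility. Banyaga \cite{Ba} proved that $G$ is simple. Buhovsky and Stoki\'c \cite{BS} proved a bounded infinitesimal analogue: given $0\neq u\in C^\infty_0(M)$, a fixed number of pullbacks of $u$ by elements of $G$ suffices to represent, as their sum, any $f\in C^\infty_0(M)$ with $\|f\|_\infty\leq1$. We prove a statement of this kind in the group itself.

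\begin{thm}\label{ThmFlex}
There are a constant $C$ and a neighbourhood $\mathcal V\subset\mathcal U$ of the identity in $G$ such that:
\begin{enumerate}
\item For every $\Phi\neq\id$, the products of at most $C/|\Phi|$ conjugates of $\Phi^{\pm1}$ cover a neighbourhood of the identity.
\item For every non-zero $u\in C^\infty_0(M)$ there are $N$ and $t_0>0$ such that, for $0<t\leq t_0$, every $\Psi\in\mathcal V$ with $\Hof{\Psi}\leq t$ is a product of at most $N$ conjugates of $\phi_u^{\pm t}$.
\end{enumerate}
\end{thm}

The orders $1/|\Phi|$ and $t$ are optimal, by the triangle inequalities for $|\cdot|$ and $\Hof{\cdot}$. The restriction to $\mathcal V$ is needed in general, see \cite[Remark 1.1]{BS}. The closest earlier result is Edtmair's smooth perfectness theorem \cite{Ed}, which bounds the commutator length near the identity. We need only a weak form of it, and include a proof (Lemma \ref{LemmaComm}). Part 1 also has an analogue in the work of Dowerk and Thom on unitary groups \cite{DT}.

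\begin{cor}\label{CorTop}
Every bi-invariant metric for which $G$ is separable is continuous. There is a neighbourhood of the identity on which all continuous bi-invariant metrics induce the same topology.
\end{cor}

The last assertion does not hold on the whole group.

\begin{prop}\label{PropSphere}
The group $\Ham(S^2)$ carries a continuous norm which is unbounded on every Hofer ball of positive radius centred at the identity.
\end{prop}

\subsection{Sketch of the proof of Theorem \ref{ThmMain}}

The proof has three parts.

\medskip\noindent\textbf{The lower bound:} For a continuous norm there are cheap shears which throw a cube far away, except for thin neighbourhoods of finitely many Lagrangian planes. Hence it is expensive to move these planes off the cube. Suppose that a map sends a Lagrangian plane to the graph of $df$. We show that about $1/\|f\|_\infty$ conjugates of this map and its inverse move the planes off the cube. This works because the action on graphs is exactly additive. See Sections \ref{SecLag} and \ref{SecLocal}.

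\medskip\noindent\textbf{Flexibility:} A diffeomorphism in $\mathcal V$ of Hofer norm $t$ is a bounded product of commutators supported on grids of cubes of size $\sqrt t$. Any map displacing a definite proportion of such a grid generates these commutators in boundedly many steps. The coloured grids and the oscillating shears are borrowed from \cite{BS}. See Section \ref{SecMicro}.

\medskip\noindent\textbf{From one path to a flow:} A rectifiable path excludes the first case of Theorem \ref{ThmDich}. The lower bound then lets us take a weak derivative of the path at a well chosen point. Averaging over conjugations turns this derivative into a smooth function $u\neq0$ with $\nu(\phi^t_u)\leq t$, and Theorem \ref{ThmFlex} applies. See Section \ref{SecProof}.

\subsection{Notation and standard facts}

We write $\|D^if\|$ for the largest uniform norm of a partial derivative of order $i$, and $[a,b]=aba^{-1}b^{-1}$. On $\R^{2n}$ we use coordinates $(x,y)\in\R^n\times\R^n$, with Hamilton's equations $\dot x=-\partial_yH$, $\dot y=\partial_xH$. Put $I_s=(-s,s)^{2n}$. After rescaling $\omega$, we fix a Darboux chart and identify it with $I_{100}$. Elements of $G$ supported there are also regarded as diffeomorphisms of $\R^{2n}$. We fix $\Theta_1,\dots,\Theta_J\in G$ such that the sets $\Theta_j(I_1)$ cover $M$, and measure derivatives on $M$ in the corresponding charts.

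\medskip\noindent\textbf{Cutting off.} If a Hamiltonian isotopy $\theta_\lambda$ of $\R^{2n}$ keeps a compact set inside $I_{100}$, then $\theta_1$ agrees near this set with an element of $G$. So if $b\in G$ is supported in this set, then $\theta_1b\theta_1^{-1}$ is conjugate to $b$ in $G$. We use this without further comment.

\medskip\noindent\textbf{Displacement} \cite{EP,BIP}\textbf{.} Suppose that $\Phi$ displaces a set $A$, i.e.\ $\Phi(A)\cap A=\emptyset$, and that $a,b$ are supported in $A$. Then $\Phi a^{-1}\Phi^{-1}$ commutes with $a$ and $b$, so
\begin{equation}\label{eqDisp}
[a,b]=[[a,\Phi],b]\ \text{ is a product of four conjugates of }\Phi^{\pm1}.
\end{equation}

\noindent\textbf{Generating functions} \cite{MS}\textbf{.} Fix a Weinstein identification $(\alpha,\beta)$ of a neighbourhood of the zero section in $T^*M$ with a neighbourhood of the diagonal in $M\times M$. For a $C^2$-small function $S$, put $\alpha_S=\alpha\circ dS$, $\beta_S=\beta\circ dS$ and $\Psi_S=\beta_S\circ\alpha_S^{-1}\in G$. The maps $\alpha_S,\beta_S$ move a point $q$ by at most $C|dS(q)|$, and the distance between $\alpha_S(q)$ and $\beta_S(q)$ is at least $C^{-1}|dS(q)|$. With the appropriate choice of sign, the Hamilton--Jacobi equation says that
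\begin{equation}\label{eqHJ}
\text{a path }\Psi_{S_\lambda}\text{ is generated by }(\partial_\lambda S_\lambda)\circ\beta_{S_\lambda}^{-1}.
\end{equation}
The \emph{canonical Hamiltonian} of $\Psi_S$ is $H_\lambda=S\circ\beta_{\lambda S}^{-1}$. It shows that $\Hof{\Psi_S}\leq\osc S$, so Hofer's norm is continuous. The flux group is discrete by Ono's theorem \cite{On}. Hence the sets $\{\Psi_S\mid\|S\|_{C^2}<\delta\}$ are $C^1$-neighbourhoods of the identity in $G$, and $S\mapsto\Psi_S$ is a homeomorphism between neighbourhoods of $0\in C^\infty_0(M)$ and $\id\in G$.

\section{A Lagrangian version of the lower bound}\label{SecLag}

For $f\in C^\infty_c(\R^n)$ let $\sigma_f(x,y)=(x,y+\nabla f(x))$. Put $L_0=\R^n\times\{0\}$ and $L_f=\sigma_f(L_0)$. In this section $\nu$ is a continuous norm.

\begin{theorem}[Lagrangian statement]\label{ThmLag}
There are $r\in(0,1)$ and $c>0$, depending on $\nu$, with the following property. If $b\in G$ is supported in $I_r$ and $b(L_0)=L_f$, where $f\in C^\infty_c((-r,r)^n)$ and $\|D^2f\|\leq1$, then $\nu(b)\geq c\|f\|_\infty$.
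\end{theorem}

\subsection{Auxiliary lemmas}

Let $e$ be the infimum of $\nu$ over the elements of $G$ displacing $I_1$. Since $\Ham_c(I_1)$ is not abelian, \eqref{eqDisp} gives $e>0$. For a positive integer $K$ put
\[Z=(K^{-1}\Z\cap[-1,1])^n,\qquad\Lambda=\R^n\times Z,\qquad X_\rho=(-9,9)^n\times(-\rho,\rho)^n .\]

\begin{lemma}\label{LemmaPlanes}
There is $K$ such that every $b\in G$ supported in $X_{100}$ with $b(\Lambda)\cap\overline{I_1}=\emptyset$ satisfies $\nu(b)\geq e/2$.
\end{lemma}

\begin{proof}
Fix a Hamiltonian flow on $M$ whose vector field on $I_{99}$ is $\sum_i\partial_{y_i}$. By continuity we can choose $K$ so that its time-$1/K$ map $T$ has $\nu(T)\leq e/4$.

Let $b$ be as in the statement. Choose $\kappa>0$ such that the compact set $b^{-1}(\overline{I_1})$ misses the $\kappa$-neighbourhood of $\Lambda$ in the maximum norm. Take a smooth function $w:\R\to[-5,5]$ with $w(s+1/K)=-w(s)$, such that $|w(s)|=5$ whenever $\operatorname{dist}(s,K^{-1}\Z)\geq\kappa$. Write $w(y)=(w(y_1),\dots,w(y_n))$, and let $W\in G$ agree on $I_{50}$ with the Hamiltonian shear $(x,y)\mapsto(x+w(y),y)$. Then $a=T^{-1}W^{-1}TW$ satisfies $\nu(a)\leq e/2$, and
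\[a(x,y)=(x+2w(y),y)\quad\text{on }I_1 .\]
Let $(x,y)\in I_1$. If every $y_i$ is at distance less than $\kappa$ from $K^{-1}\Z$, then $a(x,y)$ lies in the $\kappa$-neighbourhood of $\Lambda$, so $ba(x,y)\notin I_1$. Otherwise some $x$-coordinate of $a(x,y)$ exceeds $9$ in absolute value, so this point is fixed by $b$ and lies outside $I_1$. Thus $ba$ displaces $I_1$, and $e\leq\nu(b)+e/2$.
\end{proof}

We call $f\in C^\infty_c((-9,9)^n)$ \emph{$(\rho,\kappa)$-realizable} if some $b\in G$ supported in $X_\rho$ satisfies $b(L_0)=L_f$ and $\nu(b)\leq\kappa$.

\begin{lemma}\label{LemmaCalc}
Let $0<\rho,\rho'\leq1$.
\begin{enumerate}
\item If $f_1,\dots,f_N$ are $(\rho,\kappa)$-realizable and $\|D(f_1+\dots+f_j)\|\leq\rho'$ for all $j$, then $f_1+\dots+f_N$ is $(\rho+\rho',N\kappa)$-realizable.
\item If $f,f'$ are $(\rho,\kappa)$-realizable and $\|Df\|\leq\rho'$, then $f'-f$ is $(\rho+\rho',2\kappa)$-realizable.
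\item Let $f$ be $(\rho,\kappa)$-realizable, and let $\theta_\lambda$ be an isotopy of $\R^n$ with $\theta_0=\id$. Suppose that each $f\circ\theta_\lambda$ is supported in $[-8,8]^n$ and that $\|D(f\circ\theta_\lambda)\|<\rho$. Then $f\circ\theta_1$ is $(\rho,\kappa)$-realizable.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $b_j$ realize $f_j$, and put $F_j=f_1+\dots+f_j$. The map $\sigma_{F_{j-1}}b_j\sigma_{F_{j-1}}^{-1}$ is supported in $X_{\rho+\rho'}$, is conjugate to $b_j$, and sends $L_{F_{j-1}}$ to $L_{F_j}$. Compose these maps.

2. If $b,b'$ realize $f,f'$, take $\sigma_f^{-1}b'b^{-1}\sigma_f$.

3. The cotangent lift of $\theta_\lambda^{-1}$ sends $L_f$ to $L_{f\circ\theta_\lambda}$, and is generated by a Hamiltonian that is linear in $y$. Under this isotopy the parts of $L_f$ and of $L_0$ lying over $\supp f$ stay in a compact subset of $X_\rho$. Multiply the Hamiltonian by a function supported in $X_\rho$ and equal to $1$ near that subset. The new Hamiltonian still vanishes on $L_0$, so its time-one map $\Theta$ preserves $L_0$. Moreover $\Theta$ agrees with the lift on the two parts above, and $L_f$ coincides with $L_0$ off $\supp f$. Hence $\Theta(L_f)=L_{f\circ\theta_1}$. If $b$ realizes $f$, then $\Theta b\Theta^{-1}$ realizes $f\circ\theta_1$.
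\end{proof}

\subsection{Proof of Theorem \ref{ThmLag}}

Take $K$ from Lemma \ref{LemmaPlanes} and put
\[\mu=\frac1{12K},\qquad r=\frac{\mu}{120}.\]
Let $b,f$ be as in the theorem. We may assume that $\tau=\|f\|_\infty>0$. Note that $\|Df\|\leq r$ and $\tau\leq r^2\leq\mu$, and that $f$ is $(2r,\nu(b))$-realizable.

\medskip\noindent\textbf{Step 1: reduction to one variable.} Let $|f(p)|=\tau$, so that $df(p)=0$. With $e_1$ the first basis vector, define
\[g(s)=f\big(p+\min(s,0)\,e_1\big).\]
Then $g$ is of class $C^1$ and $|g|\leq\tau$. Its derivative is $1$-Lipschitz and supported in $[-2r,0]$, so it has total variation at most $2r$. Also $\int g'=f(p)=\pm\tau$.

For $v\in[-6,6]$ let $\ell_v(s)=\min(s-v,0)+\max(s-6,0)$, and set
\[\theta_v(x)=p+\big(\ell_v(x_1),\ell_{-6}(x_2),\dots,\ell_{-6}(x_n)\big).\]
On $[-5,5]^n$ we have $f\circ\theta_v(x)=g(x_1-v)$. Replace each function $\ell$ in this formula by $(1-\delta)\ell_\delta+\delta\,\id$, where $\ell_\delta$ is a mollification of $\ell$ at scale $\delta$. We get a diffeomorphism $\widetilde\theta_v$ of $\R^n$; put $f_v=f\circ\widetilde\theta_v$. As $\delta\to0$,
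\begin{equation}\label{eqApprox}
f_v\longrightarrow g(x_1-v)\quad\text{in }C^1([-5,5]^n).
\end{equation}
Indeed, the derivatives of $\widetilde\theta_v$ are bounded, and on this cube they converge locally uniformly off the hyperplane $x_1=v$. Near that hyperplane $\widetilde\theta_v$ is close to $p$, where $df$ vanishes.

The isotopy $(1-\lambda)\id+\lambda\widetilde\theta_v$ acts on each coordinate separately, with derivative in $(0,1]$. For small $\delta$, it sends a coordinate of absolute value at least $8$ to one of absolute value at least $1$. So Lemma \ref{LemmaCalc}(3) shows that $f_v$ is $(2r,\nu(b))$-realizable, and we have $\|Df_v\|\leq r$.

\medskip\noindent\textbf{Step 2: summing translates.} Fix $\chi\in C^\infty_c((-5,5)^n)$ with $\|D\chi\|\leq1/2$ and $\partial_1\chi=1/10$ on $[-1,1]^n$. Apply Lemma \ref{LemmaCalc}(3) to $f_v$ and the isotopy $x\mapsto x+\lambda\chi(x)e_1$, and then apply Lemma \ref{LemmaCalc}(2). We find that
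\[k_v(x)=f_v(x+\chi(x)e_1)-f_v(x)\]
is $(3r,2\nu(b))$-realizable. It is supported in $(-5,5)^n$.

Let $v$ run in increasing order through the points of $\frac\tau\mu\Z\cap[-6,6]$. There are at most $13\mu/\tau$ of them. Put $F=\sum_vk_v$ and $\gamma(s)=\sum_vg(s-v)$. A sum of the values $g'(s-v)$ over consecutive points $v$ is a Riemann sum. It differs from $\mu/\tau$ times the integral of $g'$ over an interval by at most the total variation of $g'$. Hence all partial sums of $\gamma'$ are bounded by $2\mu+2r$. For $|s|\leq5$ the full sum contains all non-zero terms of the infinite progression, so
\[|\gamma'(s)\mp\mu|\leq2r\qquad(|s|\leq5).\]
By \eqref{eqApprox}, we can choose $\delta$ so small that, on $[-5,5]^n$, each partial sum of $F$ is within $r$ in the $C^1$-norm of the corresponding partial sum of $\gamma(x_1+\chi(x))-\gamma(x_1)$. The gradient of this last function is
\[\gamma'(x_1+\chi)(e_1+\nabla\chi)-\gamma'(x_1)e_1 .\]
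Therefore the first derivatives of the partial sums of $F$ are bounded by $\frac52(2\mu+2r)+r=5\mu+6r$, and
\[\|D(F\mp\mu\chi)\|\leq6r=\mu/20 .\]
In particular,
\begin{equation}\label{eqF}
\|DF\|\leq\mu,\qquad|\partial_1F|\geq\mu/20\ \text{ on }[-1,1]^n .
\end{equation}
By Lemma \ref{LemmaCalc}(1), the function $F$ is $(6\mu,\,26\mu\,\nu(b)/\tau)$-realizable.

\medskip\noindent\textbf{Step 3: moving the planes.} Since $6\mu=1/(2K)$, the boxes $X_{6\mu}+(0,z)$, $z\in Z$, are disjoint. Translate a map realizing $F$ into each of them, and let $b_1$ be the product of the translates. Then
\[b_1(\Lambda)=\sigma_F(\Lambda),\qquad\nu(b_1)\leq26\mu(2K+1)^n\nu(b)/\tau .\]
Put $l=60/\mu=720K$. For $0\leq j<l$, the map $\sigma_{jF}b_1\sigma_{jF}^{-1}$ is supported in $X_{62}$, is conjugate to $b_1$, and sends $\sigma_{jF}(\Lambda)$ to $\sigma_{(j+1)F}(\Lambda)$. The composition of these maps sends $\Lambda$ to $\sigma_{lF}(\Lambda)$. This set misses $\overline{I_1}$, because $|\partial_1(lF)|\geq3$ on $[-1,1]^n$ by \eqref{eqF}. Lemma \ref{LemmaPlanes} now gives
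\[e/2\leq l\,\nu(b_1)\leq1560\,(2K+1)^n\,\nu(b)/\tau ,\]
which is the required inequality.\qed

\section{A local version of the lower bound}\label{SecLocal}

\begin{theorem}[Local statement]\label{ThmLocal}
There is $\delta>0$, independent of the norm, such that for every continuous norm $\nu$ there is $c>0$ with
\[\nu(\Psi_S)\geq c\,\osc S\geq c\Hof{\Psi_S}\qquad\text{whenever }\|S\|_{C^2}<\delta .\]
\end{theorem}

We define $\mathcal U=\{\Psi_S\mid\|S\|_{C^2}<\delta\}$. The theorem applies in particular to Hofer's norm, for which sharp results of this type are known \cite{BP,Mc}.

We will use the following form of the Hamilton--Jacobi equation. If the flow of a compactly supported Hamiltonian $F_\lambda$ on $\R^{2n}$ stays $C^1$-close to the identity, then it sends $L_0$ to graphs $L_{f_\lambda}$, where
\begin{equation}\label{eqHJL}
f_\lambda(x)=\int_0^\lambda F_s(x,\nabla f_s(x))\,ds .
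\end{equation}

\begin{cor}[Energy--capacity inequality]\label{CorEC}
For every continuous norm $\nu$ there is $c>0$ such that $\nu(\Phi)\geq cs^2$ whenever $\Phi$ displaces the image of $I_s$, $s\leq100$, under an element of $G$.
\end{cor}

\begin{proof}
We deduce this from Theorem \ref{ThmLag}. By conjugating and passing to a smaller cube, we may assume that $\Phi$ displaces $I_s$ with $s\leq r$. Fix two functions in $C^\infty_c(I_1)$ whose Poisson bracket does not vanish identically on $L_0$. The commutator $b$ of their flows at a small fixed time sends $L_0$ to $L_f$, where $0\neq f\in C_c^\infty((-1,1)^n)$ and $\|D^2f\|\leq1$. The rescaled commutator $b_s(z)=s\,b(z/s)$ sends $L_0$ to the graph of the differential of $s^2f(x/s)$. By \eqref{eqDisp} and Theorem \ref{ThmLag}, we get $4\nu(\Phi)\geq\nu(b_s)\geq cs^2\|f\|_\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmLocal}}

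In this proof the constants $C$ do not depend on $\nu$. Put $t=\osc S$ and $a=\|dS\|_\infty$. For small $\delta$ we have $t\leq1$. Let $\eta>0$ be a small constant, depending on $\nu$, to be chosen below.

Suppose first that $a^2\geq\eta t$. The map $\Psi_S$ is uniformly Lipschitz and moves some point by at least $a/C$. So it displaces a coordinate cube of side at least $a/C'$ in one of our charts. By Corollary \ref{CorEC}, $\nu(\Psi_S)\geq ca^2\geq c\eta t$.

Now suppose that $a^2<\eta t$. Take $r$ from Theorem \ref{ThmLag} and put $\rho=r/10$. Any two points of $M$ can be joined by a chain of points, of length bounded in terms of $\rho$, in which consecutive points are $\rho$-close in a common chart $\Theta_j(I_2)$. Apply this to a minimum and a maximum of $S$. We obtain two such consecutive points $q,p$ with
\[S(p)-S(q)\geq c_1t ,\]
where $c_1>0$ depends only on $\rho$ and $M$. We use the coordinates of that chart, translated so that $q=0$. Theorem \ref{ThmLag} holds in these coordinates with the same constants, since $\nu$ is conjugation-invariant.

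Cutting off a translation at scale $\rho$, we find $h\in\Ham_c(I_{5\rho})$ with
\[h(0)=p,\qquad\|Dh^{\pm1}\|\leq C,\qquad\|D^2h^{\pm1}\|\leq C/\rho .\]
Let $\Psi_\lambda=\Psi_{\lambda S}$, and let $H_\lambda$ be the canonical Hamiltonian. The isotopy
\[b_\lambda=\Psi_\lambda^{-1}h^{-1}\Psi_\lambda h\qquad\text{is generated by}\qquad F_\lambda=(H_\lambda\circ h-H_\lambda)\circ\Psi_\lambda .\]
The maps $\Psi_\lambda$ and $b_\lambda$ move points by at most $Ca$, and $a<\sqrt\eta$. So for small $\eta$ the function $F_\lambda$ is supported in $I_r$. The chain rule gives
\[\|Db_\lambda-\id\|\leq C(\delta+a/\rho).\]
Choose $\delta$ small independently of $\nu$, and then $\eta$ small in terms of $\rho$. Then $b_\lambda(L_0)=L_{f_\lambda}$, where $f_\lambda$ is given by \eqref{eqHJL}, is supported in $(-r,r)^n$, and satisfies $\|D^2f_\lambda\|\leq1$ and $\|Df_\lambda\|\leq Ca$.

The point $(0,\nabla f_\lambda(0))$ lies within $Ca$ of $q$. The value of $F_\lambda$ there is $S(p')-S(q')$, for some $p'$ and $q'$ within $Ca$ of $p$ and $q$ respectively. As $\|dS\|_\infty=a$, formula \eqref{eqHJL} gives
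\[f_1(0)\geq c_1t-Ca^2\geq c_1t/2 ,\]
provided that $\eta$ is small enough. By Theorem \ref{ThmLag}, $2\nu(\Psi_S)\geq\nu(b_1)\geq cc_1t/2$.\qed

\section{A microscale version of Theorem \ref{ThmFlex}}\label{SecMicro}

For $0<\eps\leq1/10$ put
\[\Gamma_\eps=20\eps\Z^{2n}\cap[-3,3]^{2n},\qquad Q_z=z+I_{3\eps}.\]
An \emph{$\eps$-commutator} is an element of $G$ conjugate to $\prod_{z\in\Gamma_\eps}[a_z,b_z]$, where $a_z,b_z\in\Ham_c(Q_z)$. The cubes $Q_z$ are disjoint, so such an element is a single commutator.

\begin{theorem}[Microscale statement]\label{ThmMicro}
There is an integer $k=k(n)\geq2$, and for each $A>0$ there is $N=N(M,A)$, with the following property. If $0<\eps\leq1/10$ and $H_\lambda\in C^\infty_0(M)$, $\lambda\in[0,1]$, is a Hamiltonian with
\begin{equation}\label{eqTame}
\|D^iH_\lambda\|\leq A\eps^{2-i}\qquad(0\leq i\leq k+1),
\end{equation}
then $\phi^1_H$ is a product of $N$ $\eps$-commutators.
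\end{theorem}

\subsection{Auxiliary lemmas}

Fix $E\in C^\infty_c(I_{1/2})$ with $\int E=1$. The next lemma is a weak form of the results of \cite{Ed}.

\begin{lemma}\label{LemmaComm}
There are integers $m$ and $k\geq 2$, depending only on $n$, with the following property. If $H_\lambda$ is supported in $\overline{I_2}$ and $\|H_\lambda\|_{C^k}\leq1$ for all $\lambda\in[0,1]$, then $\phi^1_H\phi_E^{-a}$ is a product of $m$ commutators in $\Ham_c(I_3)$, where $a=\int_0^1\!\int H_\lambda\,d\lambda$.
\end{lemma}

\begin{proof}
The symplectomorphisms supported in $\overline{I_2}$ form a Polish group. Generating functions show that those lying in $\Ham_c(I_3)$ form an open subgroup, on which the Calabi homomorphism is continuous. Its kernel $P$ in this subgroup is therefore Polish.

By Banyaga's theorem \cite{Ba}, the kernel of the Calabi homomorphism on $\Ham_c(I_3)$ is the commutator subgroup. Hence $P=\bigcup_jP_j$, where $P_j$ consists of the elements of $P$ that are products of $j$ commutators in $\Ham_c(I_3)$. Parametrizing the entries of the commutators by Hamiltonians shows that $P_j$ is analytic, so it has the Baire property. Some $P_j$ is non-meagre, and by Pettis' theorem \cite[Theorem 9.9]{Ke} the set $P_{2j}\supset P_j^{-1}P_j$ contains a neighbourhood of the identity in $P$. For some $k$, this neighbourhood contains all elements of $P$ that are sufficiently $C^{k-1}$-close to the identity.

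Divide $[0,1]$ into $l$ equal intervals, with $l=l(n)$ large. The flow of $H$ over each interval, multiplied by the element of the flow of $E$ with the opposite Calabi invariant, lies in $P_{2j}$. Since conjugates of commutators are commutators, we can take $m=2jl$.
\end{proof}

\begin{lemma}\label{LemmaGrid}
Suppose that $\Phi\in G$ displaces $\bigcup_{z\in\Gamma'}Q_z$, where $\Gamma'\subset\Gamma_\eps$ and $\#\Gamma'\geq v\,\#\Gamma_\eps>0$. Then every $\eps$-commutator is a product of at most $4\lceil1/v\rceil$ conjugates of $\Phi^{\pm1}$.
\end{lemma}

\begin{proof}
Every permutation of $\Gamma_\eps$ is induced by an element of $G$ acting by a translation on each $Q_z$. It is enough to exchange two neighbouring cubes. Move the first one by $10\eps$ in a perpendicular coordinate direction, slide the second into its place, and bring the first to the vacant place along the free corridor. Each move is a cut-off translation.

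Now split $\Gamma_\eps$ into $\lceil1/v\rceil$ parts, each of size at most $\#\Gamma'$. The product of the $[a_z,b_z]$ over one part is conjugate to a commutator of two maps supported in $\bigcup_{z\in\Gamma'}Q_z$. Apply \eqref{eqDisp}.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMicro}}

Take $m$ and $k$ from Lemma \ref{LemmaComm}. By subdividing time, we may assume that $A$ is smaller than any given constant depending only on $M$.

First write $H=H^1+\dots+H^J$, where $H^j_\lambda$ is supported in $\Theta_j(I_1)$ and has zero mean, as in \cite[Lemma 4.3]{BS}. Namely, multiply $H$ by a fixed partition of unity. Then transfer the means of the pieces along a spanning tree of the intersection graph of the cover, using fixed bump functions supported in the pairwise intersections. The coefficients of these bump functions are $O(A\eps^2)$, so each $H^j$ satisfies \eqref{eqTame} with $O(A)$ in place of $A$.

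Next fix $\chi\in C_c^\infty(I_1)$ whose integer translates sum to $1$. In the $j$-th chart write
\[H^j=\sum_{z\in\eps\Z^{2n}\cap I_{1+\eps}}H^{j,z},\qquad H^{j,z}=\chi\big((\cdot-z)/\eps\big)H^j .\]
Colour $z$ by the class of $z/\eps$ modulo $20$. Each colour class is a subset of a translate of $\Gamma_\eps$. Grouping the terms by chart and colour, we get $H=G_1+\dots+G_l$ with $l=20^{2n}J$. We list the groups chart by chart. All partial sums satisfy \eqref{eqTame} with $O(A)$ in place of $A$.

Let $\psi_i^\lambda$ be the flow of $G_1+\dots+G_i$, and $\psi_0^\lambda=\id$. Then $\phi_H^1=\prod_{i=1}^l(\psi^1_{i-1})^{-1}\psi^1_i$, and the $i$-th factor is generated by
\[G_{i,\lambda}\circ\psi^\lambda_{i-1}=\sum_{z\text{ of one colour}}H_\lambda^{j,z}\circ\psi^\lambda_{i-1}.\]
Near $z$ use the coordinate $w=(\cdot-z)/\eps$, and divide Hamiltonians by $\eps^2$. In these terms all the above Hamiltonians are $O(A)$ in $C^{k+1}$, so $\psi_{i-1}^\lambda$ is $O(A)$-close to the identity in $C^k$. For small $A$, the rescaling of $H_\lambda^{j,z}\circ\psi^\lambda_{i-1}$ is thus supported in $I_2$ and has $C^k$-norm at most $1$. Since $\psi_{i-1}^\lambda$ preserves volume, its integral over space and time is
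\[a_{j,z}=\eps^{-2n-2}\int_0^1\!\!\int H^{j,z}_\lambda\,d\lambda,\qquad\text{and}\qquad\sum_za_{j,z}=0 .\]
Put $E_z=\eps^2E((\cdot-z)/\eps)$. By Lemma \ref{LemmaComm}, the $i$-th factor is a product of $m$ $\eps$-commutators and of the map $\prod\phi_{E_z}^{a_{j,z}}$, taken over its colour class. The set of $\eps$-commutators is invariant under conjugation. So $\phi_H^1$ is a product of $ml$ $\eps$-commutators and of $R_1\cdots R_J$, where
\[R_j=\prod_{z\in\eps\Z^{2n}\cap I_{1+\eps}}\phi_{E_z}^{a_{j,z}}\qquad\text{in the $j$-th chart}.\]

It remains to treat $R_j$. The functions $E_z$ have disjoint supports, so their flows commute. List the points of the lattice box as $z_1,\dots,z_p$, with consecutive points adjacent, and put $s_i=a_{j,z_1}+\dots+a_{j,z_i}$. Since $s_p=0$,
\[R_j=\prod_{i<p}\phi_{E_{z_i}}^{s_i}\phi_{E_{z_{i+1}}}^{-s_i}=\prod_{i<p}\big[\phi_{E_{z_i}}^{s_i},T_i\big],\]
where $T_i\in\Ham_c(Q_{z_i})$ translates $\supp E_{z_i}$ by $z_{i+1}-z_i$. These factors commute. Grouping them by the colour of $z_i$, we see that $R_j$ is a product of $20^{2n}$ $\eps$-commutators.\qed

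\subsection{Proof of Theorem \ref{ThmFlex}}

\noindent\textbf{Part 1.} After a conjugation, there is a compact set $Y\subset I_1$ containing no fixed point of $\Phi$, with $\Vol Y\geq|\Phi|\Vol M/(2J)$. Divide $I_1$ into equal cubes, so small that no point of $Y$ lies in the same closed cube as its image. Select each open cube independently with probability $1/2$, and let $B'$ be the union of the selected ones. The open set
\[B=B'\setminus\Phi^{-1}(\overline{B'})\]
is displaced by $\Phi$, and almost every point of $Y$ belongs to it with probability at least $1/4$. So for some selection we have $\Vol B\geq\frac14\Vol Y$.

For a small enough $\eps$, the cubes $Q_z$ contained in $B$ make up a proportion at least $c|\Phi|$ of $\Gamma_\eps$, where $c>0$ depends only on $M$. Fix such an $\eps$. If $\Psi$ is close enough to the identity, its canonical Hamiltonian, normalized to have zero mean, satisfies \eqref{eqTame} with $A=1$. Theorem \ref{ThmMicro} and Lemma \ref{LemmaGrid} complete the proof.

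\medskip\noindent\textbf{Part 2.} Let $\mathcal V=\{\Psi_S\mid\|S\|_{C^{k+2}}<\delta\}$, with $\delta$ as in Theorem \ref{ThmLocal}. Suppose that $\Psi_S\in\mathcal V$ and $\Hof{\Psi_S}\leq t$, and put $\eps=\sqrt t$. Theorem \ref{ThmLocal}, applied to Hofer's norm, gives $\osc S\leq Ct$. The normalized canonical Hamiltonian is therefore $O(\eps^2)$ uniformly, and it is bounded in $C^{k+1}$. By interpolation its first derivatives are $O(\eps)$. So \eqref{eqTame} holds with $A$ depending only on $M$, and $\Psi_S$ is a bounded product of $\eps$-commutators.

Near a regular point of $u$ there are Darboux coordinates in which $u=x_1+\mathrm{const}$. Any two germs of Darboux charts differ by an element of $G$. So after a conjugation we may assume that $u=x_1+\mathrm{const}$ on $I_\rho$, for some $\rho\in(0,1)$. There $\phi^t_u$ is the translation by $t$ in the $y_1$-direction.

Choose a smooth $20\eps$-periodic function $w$ with $|w|\leq\rho/4$ and $w'=-\rho/(20\eps)$ on $[-4\eps,4\eps]$. Let $W\in G$ agree on $I_2$ with the shear $x_1\mapsto x_1+w(y_1)$. Put $l=\lceil200/\rho\rceil$ and
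\[\Phi=\phi_u^{-lt}\,W^{-1}\phi_u^{lt}\,W .\]
This is a product of $2l$ conjugates of $\phi_u^{\pm t}$. For small $t$ we have $lt\leq\eps$, and $\Phi$ translates each cube $Q_z\subset I_{\rho/2}$, $z\in\Gamma_\eps$, in the $x_1$-direction by
\[w(y_1)-w(y_1+lt)=l\rho\eps/20\in[10\eps,11\eps].\]
Hence $\Phi$ displaces the union of these cubes. For small $t$, their proportion in $\Gamma_\eps$ is bounded below in terms of $\rho$ and $n$. Lemma \ref{LemmaGrid} completes the proof.\qed

\section{Proofs of Theorems \ref{ThmMain} and \ref{ThmDich}}\label{SecProof}

\subsection{Proof of Theorem \ref{ThmDich} and Corollary \ref{CorTop}}

If the first case fails, there are $\Phi\neq\id$ with $\nu(\Phi)/|\Phi|$ arbitrarily small. By Theorem \ref{ThmFlex}(1), we have $\nu\leq C\nu(\Phi)/|\Phi|$ on a neighbourhood of the identity. Thus $\nu$ is continuous at the identity, and hence everywhere. The lower bound on $\mathcal U$ is Theorem \ref{ThmLocal}.

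Fix a non-zero $u\in C_0^\infty(M)$. Looking near a regular point of $u$, we see that $|\phi_u^t|$ is bounded away from $0$ for small $t\neq0$. So in the first case $\nu$ is not continuous, and $G$ contains an uncountable uniformly $\nu$-separated set. This proves the theorem and the first assertion of the corollary.

Finally, let $\nu$ be continuous. For $\Psi\in\mathcal V$ we have $\nu(\Psi)\geq c\Hof{\Psi}$. If moreover $t=\Hof{\Psi}\leq t_0$, then $\nu(\Psi)\leq N\nu(\phi_u^t)$, which tends to $0$ with $t$. Hence $\nu$ induces the Hofer topology on any neighbourhood $\mathcal V'$ of the identity with $(\mathcal V')^{-1}\mathcal V'\subset\mathcal V$.\qed

\subsection{From a rectifiable path to a flow}

\begin{prop}\label{PropFlow}
Suppose that a non-constant continuous path has finite length with respect to a norm $\nu$. Then $\nu$ is continuous, and there is a non-zero $u\in C^\infty_0(M)$ such that $\nu(\phi_u^t)\leq t$ for all $t\geq0$.
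\end{prop}

\begin{proof}
Passing to a subpath $(g_s)_{s\in[0,1]}$, we may assume that $g_0\neq g_1$.

\medskip\noindent\textbf{Step 1: continuity.} For a partition $(s_i)$ of $[0,1]$,
\[\sum_i|g_{s_i}^{-1}g_{s_{i+1}}|=\frac1{\Vol M}\int_M\#\{i\mid g_{s_i}(x)\neq g_{s_{i+1}}(x)\}\,d\Vol(x).\]
As the mesh tends to $0$, the integrand tends to infinity at each $x$ with $g_0(x)\neq g_1(x)$, because the steps of the trajectory of $x$ become uniformly small. By Fatou's lemma the path has infinite length for $|\cdot|$. So the first case of Theorem \ref{ThmDich} is excluded, and $\nu$ is continuous.

\medskip\noindent\textbf{Step 2: a weak derivative.} Choose $f,w\in C^\infty(M)$ such that
\[I(s)=\int_M(f\circ g_s)\,w\,\omega^n\]
satisfies $I(0)\neq I(1)$. Let $\mathcal L[s,s']$ be $s'-s$ plus the length of the path over $[s,s']$. For some $c>0$, the inequality
\[|I(s')-I(s)|\geq c\,\mathcal L[s,s']\]
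holds for $[s,s']=[0,1]$. Since $\mathcal L$ is additive, whenever it holds for an interval, it holds for one of its halves. So it holds for a nested sequence of intervals $[s_i,s_i']$ shrinking to a point $s_*$.

Put $\gamma_i=g_{s_i'}g_{s_i}^{-1}$ and $\tau_i=\nu(\gamma_i)$. Then $\gamma_i\to\id$, $0<\tau_i\to0$, and
\begin{equation}\label{eqDI}
|I(s_i')-I(s_i)|\geq c\tau_i .
\end{equation}
For large $i$ write $\gamma_i=\Psi_{S_i}$, with $S_i\to0$ in $C_0^\infty(M)$. Theorem \ref{ThmLocal} gives $\|S_i\|_\infty\leq C\tau_i$. The functions $S_i$ are bounded in every $C^j$, so interpolation yields
\begin{equation}\label{eqInterp}
\|S_i\|_{C^j}=O(\tau_i^{1-\kappa})\qquad\text{for every $j$ and every }\kappa>0 .
\end{equation}
Passing to a subsequence, we may assume that $S_i/\tau_i$ converges weak-$*$ in $L^\infty(M)$ to a zero-mean function $S_\infty$.

We have $f\circ\gamma_i-f=df(X_{S_i})+O(\|S_i\|_{C^2}^2)$ uniformly on $M$. Changing variables and integrating by parts, we get
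\[I(s_i')-I(s_i)=\int_M(f\circ\gamma_i-f)\,(w\circ g_{s_i}^{-1})\,\omega^n=\int_MS_i\;d(w\circ g_{s_i}^{-1})(X_f)\,\omega^n+o(\tau_i).\]
The functions $w\circ g_{s_i}^{-1}$ converge in $C^1$. So \eqref{eqDI} shows that $S_\infty\neq0$.

\medskip\noindent\textbf{Step 3: averaging.} Take functions $u_1,\dots,u_D$ whose differentials span every cotangent space of $M$. For $a\in\R^D$ let $h_a$ be the time-one map of $\sum a_pu_p$. Near $a=0$, the map $a\mapsto h_a(x)$ is a submersion for every $x\in M$. So if $\rho$ is a smooth probability density on $\R^D$ supported near $0$, the operator
\[\mathcal AS=\int(S\circ h_a)\,\rho(a)\,da\]
has a smooth kernel. Therefore $\mathcal AS_i/\tau_i$ converges in $C^\infty$ to $u:=\mathcal AS_\infty\in C^\infty_0(M)$. As the support of $\rho$ shrinks, $\mathcal AS_\infty\to S_\infty$ in $L^1$. We fix $\rho$ so that $u\neq0$.

For every $m$ there are points $a_1,\dots,a_m$ in a fixed ball containing $\supp\rho$, not necessarily distinct, such that for all $C^1$ functions $F$ on this ball
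\[\Big|\frac1m\sum_{p=1}^mF(a_p)-\int F\rho\Big|\leq Cm^{-1/(D+1)}\|F\|_{C^1}.\]
To find them, cut the ball into cells of side $m^{-1/(D+1)}$ and round the masses of the cells to multiples of $1/m$. Take $m=m_i=\lceil\tau_i^{-1/2}\rceil$, and put $t_i=m_i\tau_i\sim\tau_i^{1/2}$. By \eqref{eqInterp} with $\kappa<1/(2D+2)$,
\begin{equation}\label{eqSum}
\sum_{p=1}^{m_i}S_i\circ h_{a_p}=m_i\big(\mathcal AS_i+o(\tau_i)\big)=t_i\big(u+o(1)\big)\qquad\text{in every }C^j .
\end{equation}
Define
\[\psi_i=\prod_{p=1}^{m_i}h_{a_p}^{-1}\gamma_ih_{a_p},\qquad\text{so that}\qquad\nu(\psi_i)\leq t_i .\]

\medskip\noindent\textbf{Step 4: passing to the limit.} Suppose that a Hamiltonian $G_\lambda$, piecewise smooth in $\lambda\in[0,1]$, has $C^{j+3}$-norm at most $\eta$, with $\eta$ small. Then its flow has the form $\Psi_{R_\lambda}$, where $dR_\lambda=O(\eta)$ in $C^{j+1}$. By \eqref{eqHJ} we may take $\partial_\lambda R_\lambda=G_\lambda\circ\beta_{R_\lambda}$, and so
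\[R_1=\int_0^1G_\lambda\,d\lambda+O(\eta^2)\qquad\text{in }C^j .\]
Apply this to the concatenation of the canonical Hamiltonians of $\gamma_i$, composed with the maps $h_{a_p}$ and sped up by the factor $m_i$. It generates $\psi_i$. By \eqref{eqInterp} with $\kappa=1/8$ we can take $\eta=O(\tau_i^{3/8})$, and then $\eta^2=o(t_i)$. The time integral of the concatenation differs from the sum in \eqref{eqSum} by $O(m_i\tau_i^{7/4})=o(t_i)$ in every $C^j$. Hence
\[\psi_i=\Psi_{t_iv_i},\qquad\text{where }v_i\to u\text{ in }C^\infty .\]
The path $s\mapsto\Psi_{sv_i}$, $s\in[0,t_i]$, is generated by $v_i\circ\beta_{sv_i}^{-1}$. These Hamiltonians converge to $u$ in $C^\infty$, uniformly in $s$. By continuous dependence of flows on the Hamiltonian, $\psi_i^{\lfloor t/t_i\rfloor}\to\phi_u^t$ in $G$ for every $t\geq0$. These powers have norm at most $t$, and $\nu$ is continuous. Hence $\nu(\phi^t_u)\leq t$.
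\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}}

By Proposition \ref{PropFlow} the norm $\nu$ is continuous, so the lower bound on $\mathcal U$ is Theorem \ref{ThmLocal}. Apply Theorem \ref{ThmFlex}(2) to the function $u$ given by the proposition. We get
\[\nu(\Psi)\leq N\Hof{\Psi}\qquad\text{for all }\Psi\in\mathcal V\text{ with }\Hof{\Psi}\leq t_0 .\]
Any Hamiltonian isotopy can be subdivided so that this inequality applies to all its increments. Summing, we find that $\nu(\phi^1_H)\leq N\int_0^1\osc H_\lambda\,d\lambda$ for every $H$. Thus $\nu\leq N\Hof{\cdot}$ on $G$.

Finally, suppose that $\nu$ defines a length metric. Then it has non-constant paths of finite length, so both bounds hold. Subdivide any continuous path from $\id$ to $\Psi$ so that its increments lie in $\mathcal U$. The lower bound shows that its length is at least $C^{-1}\Hof{\Psi}$. Taking the infimum over all paths gives $\nu\geq C^{-1}\Hof{\cdot}$ on $G$.\qed

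\section{Proof of Proposition \ref{PropSphere}}

Let $\cl$ denote the commutator length on $\Ham(S^2)$. It is finite by Banyaga's theorem, and bounded near the identity by Theorem \ref{ThmMicro}. For integers $k\geq1$ put
\[\nu_k(\Psi)=\inf\{k\Hof{a}+\cl(b)\mid\Psi=ab\},\qquad\nu=\sup_kk^{-1/2}\nu_k .\]
Each $\nu_k$ is symmetric, subadditive and conjugation-invariant. Taking $b=\id$ or $a=\id$ gives the upper bound in
\[\min(\Hof{\Psi},1)\leq\nu(\Psi)\leq\big(\Hof{\Psi}\,\cl(\Psi)\big)^{1/2},\]
and the lower bound comes from $k=1$. So $\nu$ is a continuous norm.

Give $S^2$ area $1$. We use the link quasimorphisms $\mu_k:\Ham(S^2)\to\R$ of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith (\cite[Theorems 7.6 and 7.7]{CG1}, see also \cite[Section 2]{CG2}). They have the following properties:
\begin{itemize}
\item $\mu_k$ is a homogeneous quasimorphism with defect at most $2/k$.
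\item $\mu_k$ is $1$-Lipschitz with respect to Hofer's metric.
\item If $H\in C^\infty_0(S^2)$ equals $1$ on $k$ disjoint circles cutting the sphere into regions of equal area, then $\mu_k(\phi_H^t)=t$.
\end{itemize}
The first property gives $|\mu_k(b)|\leq4\cl(b)/k$. Together with the second, it implies that $k|\mu_k|\leq4\nu_k$. Choose $H_k$ as in the third property, with $|H_k|\leq1$, and let $\Psi_k$ be its flow at time $k^{-1/4}$. Then
\[\Hof{\Psi_k}\leq2k^{-1/4}\to0,\qquad\nu(\Psi_k)\geq\tfrac14k^{1/2}\mu_k(\Psi_k)=\tfrac14k^{1/4}\to\infty .\]
This proves the proposition.\qed

\begin{thebibliography}{99}\small

\bibitem{Ba} A. Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique, \emph{Comment. Math. Helv.} 53 (1978).

\bibitem{BP} M. Bialy, L. Polterovich, Geodesics of Hofer's metric on the group of Hamiltonian diffeomorphisms, \emph{Duke Math. J.} 76 (1994).

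\bibitem{BO} L. Buhovsky, Y. Ostrover, On the uniqueness of Hofer's geometry, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem{BS} L. Buhovsky, M. Stoki\'c, Flexibility of the adjoint action of the group of Hamiltonian diffeomorphisms, arXiv:2303.04106.

\bibitem{BS2} L. Buhovsky, M. Stoki\'c, Flexibility of the Hamiltonian adjoint action and classification of bi-invariant metrics, arXiv:2510.26590.

\bibitem{BIP} D. Burago, S. Ivanov, L. Polterovich, Conjugation-invariant norms on groups of geometric origin, \emph{Adv. Stud. Pure Math.} 52 (2008).

\bibitem{CG1} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini, I. Smith, Quantitative Heegaard Floer cohomology and the Calabi invariant, \emph{Forum Math. Pi} 10 (2022).

\bibitem{CG2} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini, I. Smith, Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces, arXiv:2206.10749.

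\bibitem{DT} P. Dowerk, A. Thom, Bounded normal generation and invariant automatic continuity, \emph{Adv. Math.} 346 (2019).

\bibitem{Ed} O. Edtmair, Smooth perfectness of Hamiltonian diffeomorphism groups, arXiv:2509.16327.

\bibitem{EP} Y. Eliashberg, L. Polterovich, Bi-invariant metrics on the group of Hamiltonian diffeomorphisms, \emph{Internat. J. Math.} 4 (1993).

\bibitem{Ho} H. Hofer, On the topological properties of symplectic maps, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem{Ke} A. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{LM} F. Lalonde, D. McDuff, The geometry of symplectic energy, \emph{Ann. of Math.} 141 (1995).

\bibitem{Le} L. Lempert, On the adjoint action of the group of symplectic diffeomorphisms, \emph{Pure Appl. Math. Q.} 18 (2022).

\bibitem{Mc} D. McDuff, Geometric variants of the Hofer norm, \emph{J. Symplectic Geom.} 1 (2002).

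\bibitem{MS} D. McDuff, D. Salamon, \emph{Introduction to Symplectic Topology}, 3rd ed., Oxford University Press, 2017.

\bibitem{On} K. Ono, Floer--Novikov cohomology and the flux conjecture, \emph{Geom. Funct. Anal.} 16 (2006).

\bibitem{OW} Y. Ostrover, R. Wagner, On the extremality of Hofer's metric on the group of Hamiltonian diffeomorphisms, \emph{Int. Math. Res. Not.} (2005).

\end{thebibliography}

\end{document}
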